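\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\RHom}{R\mathcal{H}om}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\DR}{DR}
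\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Hodge-to-de Rham degeneration for complex Lagrangian intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ and $M$ be Lagrangian submanifolds of a complex symplectic manifold, with
square roots of their canonical bundles. Suppose that $L\cap M$ is compact and that
$L$ is K\"ahler near it. We prove that the Ext groups between the square roots have
the same dimensions as the cohomology groups of the vanishing cycle sheaf of
$L\cap M$, however singular the intersection may be. This settles the degeneration
problem of Behrend and Fantechi, in the form it takes for deformation quantization
modules. It was known for clean intersections and for graphs in a cotangent bundle.
Our construction echoes a principle that Perutz and Sheridan used for Fukaya categories: the
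Kodaira--Spencer class along the formal parameter is the symplectic class. Here that
class has a preferred primitive, and the resulting connection defines a canonical
filtration on the Ext groups, whose graded pieces are Hodge-theoretic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Standing assumptions}\label{subsec:setup}

Let $(X,\omega)$ be a complex symplectic manifold of complex dimension $2n$, and let
$L,M\subset X$ be closed complex Lagrangian submanifolds. Fix square roots
$K_L^{1/2}$ and $K_M^{1/2}$ of their canonical bundles.

Let $Z:=L\cap M$, regarded as a complex analytic subspace. We assume that $Z$ is
compact, and that some neighbourhood of $Z$ in $L$ is K\"ahler. We allow $Z$ to be
singular and non-reduced.

\subsection{Two invariants of the intersection}

The first invariant is coherent: it is the graded vector space
\[ \Ext^\bullet := \Ext^\bullet_{\cO_X}\big(K_L^{1/2},K_M^{1/2}\big). \]

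The second is topological. Near a point of $Z$ one can identify $X$ with $T^*L$ so
that $M$ is the graph of $df$, and $Z$ is the critical locus of $f$. The function $f$
depends on the identification. Nevertheless, the vanishing cycles of these functions
glue to a perverse sheaf $P$ on $Z$, with a monodromy automorphism
\cite{BBDJS,Bussi}. Its cohomology $H^\bullet(Z,P)$ is an algebraic model for the
Floer cohomology of $L$ and $M$.

Deformation quantization relates the two. It provides a perfect complex
$R\Gamma(\cK)$ over $\C[[\hbar]]$, whose special fibre has cohomology $\Ext^\bullet$
and whose generic fibre has cohomology $H^{\bullet-n}(Z,P)\otimes\C((\hbar))$; the
last statement is a theorem of Gunningham and Safronov \cite{GS}. So there is a
spectral sequence
\begin{equation}\label{eqn:ss}
\Ext^\bullet\otimes\,\C((\hbar)) \Longrightarrow H^{\bullet-n}(Z,P)\otimes \C((\hbar)).
\end{equation}
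For the zero section of a cotangent bundle intersected with itself, this is the
Hodge-to-de Rham spectral sequence.

\subsection{The degeneration problem}

\begin{conj}\label{conj:BF}
Under the assumptions of \S\ref{subsec:setup}, the spectral sequence \eqref{eqn:ss}
degenerates.
\end{conj}

The problem goes back to Behrend and Fantechi \cite[\S 5]{BF}; see also Kapustin
\cite{Kapustin} for the physical motivation. As far as we know, there are two
substantial cases in the literature.

The first is that of a global chart: $X=T^*L$ and $M$ is the graph of $df$. Here
the statement is the theorem of Barannikov and Kontsevich on the twisted de Rham
complex. Sabbah proved it using Hodge modules \cite{Sabbah}, and Ogus and Vologodsky
proved it by reduction modulo $p$ \cite{OV}.

The second is that of a clean intersection, where $P$ is a shifted local system and
classical Hodge theory applies. This is due to Mladenov, who also proves formality
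theorems in that setting \cite{Ml1,Ml2}.

In general there is no holomorphic Weinstein neighbourhood of $L$, so one has neither
a global function nor a smooth intersection. Moreover $\cK$ is a complex, and cannot
be recovered from local models by gluing in an abelian category.

\begin{rmk}
The formulation in \cite{BF} predates $P$. It uses a complex of Ext sheaves on the
de Rham side. Conjecture \ref{conj:BF} is the version with $P$ and with square roots
of the canonical bundles. We make no claim about that complex of Ext sheaves.
\end{rmk}

\subsection{The Kodaira--Spencer class}\label{subsec:ksintro}

Perutz and Sheridan \cite{PS} consider the class $\mathsf{KS}(q\partial_q)$ obtained
by differentiating the structure constants of the Fukaya category in the Novikov
parameter. Their argument rests on two facts. This class is the image of the
symplectic class. It is also intrinsic, so it can be computed in any convenient model,
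where its powers reflect the monodromy. These facts have analogues here, with $\hbar$ in
place of $q$.

In a chart, let $\lambda$ be the Liouville primitive of $\omega$. The quantization of
$M$ is the connection $d-\hbar^{-1}\lambda|_M$. Applying $\hbar\partial_\hbar$ to its
coefficients gives the cocycle
\begin{equation}\label{eqn:ks}
\mathsf{KS}(\hbar\partial_\hbar)=\hbar^{-1}\lambda|_M .
\end{equation}
In \cite{PS} the point is that the Kodaira--Spencer class is as far from zero as
possible. Here it vanishes, and it has a preferred primitive: $\lambda|_M=df$, where
$f$ vanishes on the set $Z$. Hence $\hbar\partial_\hbar$ lifts to the operator
\begin{equation}\label{eqn:nabla}
\nabla:=\hbar\partial_\hbar+\hbar^{-1}f ,
\end{equation}
which commutes with the connection. The eigenvalues of $\nabla$ define a filtration.
We will show that its reduction modulo $\hbar$ is intrinsic, although $f$ is not.

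\subsection{Main theorem}

\begin{main}\label{thm:A}
Conjecture \ref{conj:BF} holds. That is, for every $k$,
\[ \dim_\C \Ext^k_{\cO_X}\big(K_L^{1/2},K_M^{1/2}\big)=\dim_\Q H^{k-n}(Z,P), \]
and $H^k(X,\cK)$ is a free $\C[[\hbar]]$-module.
\end{main}

The proof gives more. For $0\le\alpha<1$, let $H^j_\alpha\subset H^j(Z,P)\otimes\C$
be the generalized eigenspace of the monodromy for the eigenvalue
$e^{-2\pi i\alpha}$. It has an increasing Hodge filtration $F$, which we index as in
\S\ref{subsec:V}. Let $N$ be the logarithm of the unipotent part of the monodromy on
$H^{k-n}(Z,P)$.

\begin{main}\label{thm:B}
The space $\Ext^k$ has a canonical finite decreasing filtration $V$, indexed by $\Q$,
with canonical isomorphisms
\[ \gr_V^{\alpha+p}\Ext^k\;\cong\;\gr^F_pH^{k-n}_\alpha
   \qquad(0\le\alpha<1,\ p\in\Z). \]
Multiplication by the local functions $f$ defines an operator
$\kappa\colon\gr_V^\beta\Ext^k\to\gr_V^{\beta+1}\Ext^k$, and
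$\rk\kappa^m=\rk N^m$ for all $m\ge0$.
\end{main}

The operator $\kappa$ is the polar part of \eqref{eqn:nabla}. So the last assertion is
the counterpart of the relation, in \cite{PS}, between powers of the Kodaira--Spencer
class and maximal unipotence.

Both theorems are proved in \S\ref{subsec:pf}. Here is the outline. In one chart,
$\nabla$ defines Saito's microlocal $V$-filtration on $\cO_M$. Its associated graded
is the associated graded of the vanishing cycle Hodge module. The main new step,
Proposition \ref{prop:indep}, shows that the filtration and this identification are
independent of the chart, once $\cO_M$ is replaced by $K_M^{1/2}$. These are
statements about sheaves, so they glue. They yield a second spectral sequence, which
runs in the opposite direction to \eqref{eqn:ss}, from $H^{\bullet-n}(Z,P)$ to
$\Ext^\bullet$. Both must therefore degenerate.

\begin{rmk}
Several ingredients are borrowed. The use of the $V$-filtration and Saito's
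strictness theorem follows Sabbah's proof for a global chart \cite{Sabbah}. The
microlocal $V$-filtration is from \cite{Sa94}; see also \cite{MSS}. Filtering a
microlocal module along a Lagrangian is an idea of Kashiwara and Kawai \cite{KK}.
Lifts of $\hbar\partial_\hbar$ to quantization modules appear in \cite{DK,GS}.
\end{rmk}

\subsection{Examples}

\begin{example}
If $Z$ is a point, then $\Ext^n$ is the Jacobian ring of $f$, up to a twist by a line.
The jumps of $V$ are the spectral numbers of $f$, shifted by $-n$. Theorem
\ref{thm:B} reduces to results of Varchenko and Scherk--Steenbrink \cite{Var,SS}.
\end{example}

\begin{example}
The sheaf $P$ depends only on $Z$ as an oriented d-critical locus \cite{BBDJS}. By
Theorem \ref{thm:A}, so do the numbers $\dim\Ext^{n+j}$. In particular they do not
depend on how that locus is presented as a Lagrangian intersection.
\end{example}

\begin{example}
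The K\"ahler assumption cannot be dropped. Let $L=M$ be the Iwasawa threefold, as the
zero section of its cotangent bundle. Then $\dim\Ext^1=h^{1,0}+h^{0,1}=5$, whereas
$b_1(L)=4$.
\end{example}

\section{Vanishing cycles and quantization}\label{sec:inputs}

This section fixes notation and states the results that we take from the literature.

\subsection{Charts}\label{subsec:charts}

Let $I\subset\cO_X$ be the ideal of $L$. We write $J$ for the ideal of $Z$, in either
$\cO_L$ or $\cO_M$.

\begin{defn}
A \emph{chart} at $z\in Z$ is a germ of a symplectomorphism
$\chi\colon(X,z)\to(T^*L,z)$, which is the identity on $L$ and takes $M$ to the graph
of a one-form. That form equals $df$ for a unique germ $f$ with $f(z)=0$, called the
\emph{potential}. Composing $\chi$ with the bundle projection gives an isomorphism of
germs $\pi\colon M\to L$. A \emph{frame} is an isomorphism
$r\colon\pi^*K_L^{1/2}\to K_M^{1/2}$ whose square is the pullback of $n$-forms.
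\end{defn}

Charts exist by the Darboux--Weinstein theorem, because one can choose the cotangent
fibre to be transverse to $T_zM$. Each chart has two frames $\pm r$. We represent the
germs on a small neighbourhood $U$ of $z$ in $L$. Then $J$ is the Jacobian ideal of
$f$, the function $f$ vanishes on the set $Z\cap U$, and $\pi$ is the identity on the
subspace $Z$.

A vector field $\xi$ on $U$ defines a fibrewise linear function $p_\xi$ on $T^*U$. We
identify $T_L\cong I/I^2$ by $\xi\mapsto -p_\xi\circ\chi$. This depends only on
$\omega$. Note that $p_\xi$ restricts to $\xi(f)$ on the graph of $df$.

\subsection{The perverse sheaf}\label{subsec:P}

Let $\phi_f$ denote the perverse sheaf of vanishing cycles of $\Q_U[n]$ along $f$. If
$f\equiv0$, this is $\Q_U[n]$. Each framed chart determines an isomorphism of germs
\[ \theta_{\chi,r}\colon P\xrightarrow{\ \sim\ }\phi_f , \]
compatible with monodromy, and these have the following properties.
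\begin{enumerate}
\item[(P1)] $\theta_{\chi,-r}=-\theta_{\chi,r}$.
\item[(P2)] Let $(\chi_t,r_t)$ be a holomorphic family of framed charts at $z$,
parametrized by a disc, with potentials $f_t$. Let $\psi_t$ be a holomorphic family of
automorphisms of the germ $(L,z)$, equal to the identity on $Z$, with
$\psi_{t_0}=\mathrm{id}$ and $f_t\circ\psi_t=f_{t_0}$. Then
$\theta_{\chi_t,r_t}=\psi_{t*}\circ\theta_{\chi_{t_0},r_{t_0}}$.
\end{enumerate}

\begin{rmk}
This is the complex analytic case of \cite[Theorem 6.9]{BBDJS}, applied to the
oriented d-critical structure on $Z$ from \cite{Bussi}. Frames are the local sections
of the $\Z/2$-torsor which appears there. The map $\psi_t$ is an embedding of critical
charts of codimension zero. So that theorem gives (P2), with $r_t$ replaced by the
frame obtained from $r_{t_0}$ using $d\psi_t$. This frame is continuous in $t$ and
equals $r_{t_0}$ at $t_0$, hence it is $r_t$.
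\end{rmk}

\subsection{Quantization}\label{subsec:DQ}

There is a canonical algebroid over $\C[[\hbar]]$ quantizing $\cO_X$. It has coherent
modules without $\hbar$-torsion which quantize $K_L^{1/2}$ and $K_M^{1/2}$. Let $\cK$
be the derived sheaf Hom from the first module to the second.
\begin{enumerate}
\item[(Q1)] $R\Gamma(X,\cK)$ is a perfect complex of $\C[[\hbar]]$-modules. Its
derived reduction modulo $\hbar$ has cohomology $\Ext^\bullet$.
\item[(Q2)] $\cK[\hbar^{-1}]\cong P[-n]\otimes_\Q\C((\hbar))$.
\end{enumerate}

\begin{rmk}
The algebroid is constructed in \cite{PoS} and the modules in \cite{DS}. Statement
(Q1) is the finiteness theorem of \cite[Chapter 3]{KS}, and uses the compactness of
$Z$. Statement (Q2) is the main theorem of \cite{GS}. We use (Q1) and (Q2) only in
\S\ref{subsec:pf}.
\end{rmk}

\subsection{The $V$-filtration}\label{subsec:V}

Let $f$ be a holomorphic function on a connected manifold $U$, vanishing on its
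critical set. Consider the $\cD_U[\hbar^{\pm1}]$-module
\[ \tB_f:=\cO_U[\hbar^{\pm1}]\,\delta,\qquad
   \xi(g\delta)=\big(\xi(g)-\hbar^{-1}\xi(f)\,g\big)\delta , \]
with the increasing filtration $F_p\tB_f:=\hbar^{-p}\cO_U[\hbar]\delta$. One should
think of $\delta$ as $e^{-f/\hbar}$. The operator $\nabla$ of \eqref{eqn:nabla}
commutes with $\cD_U$.

The submodule $B_f:=\cO_U[\hbar^{-1}]\delta$ is the direct image of $\cO_U$ under the
graph embedding into $U\times\C_w$, where $\partial_w=\hbar^{-1}$ and
$w=f+\hbar^2\partial_\hbar$. Thus $\nabla=\partial_ww$. Let $V^\alpha B_f$ be the
Kashiwara--Malgrange filtration, indexed so that $\nabla-\alpha$ is nilpotent on
$\gr_V^\alpha$. Locally its jumps lie in $\frac1d\Z$ for some $d$. It has the
following properties.
\begin{enumerate}
\item[(V1)] Each $F_pV^\alpha B_f$ is $\cO_U$-coherent, and
$\cO_U\delta\subset V^0B_f$. Each $\gr^F\gr_V^\alpha B_f$ is locally finitely
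generated over $\Sym T_U$.
\item[(V2)] For $\alpha>0$, the map
$w\colon F_pV^\alpha B_f\to F_pV^{\alpha+1}B_f$ is bijective.
\item[(V3)] There is a unique filtration of $\tB_f$ satisfying
\[ V^\alpha\tB_f=V^\alpha B_f\oplus\hbar\,\cO_U[\hbar]\delta\quad(\alpha\le1),
   \qquad \hbar V^\alpha\tB_f=V^{\alpha+1}\tB_f\quad(\alpha\in\Q). \]
Its terms are $\cD_U[\hbar]$-submodules.
\end{enumerate}
By (V3), $\gr_V^\alpha B_f=\gr_V^\alpha\tB_f$ as filtered modules when $\alpha<1$. We
set
\[ \Phi_{f,\alpha}:=\gr_V^\alpha\tB_f,\qquad
   \Phi_f:=\bigoplus_{0\le\alpha<1}\Phi_{f,\alpha}, \]
with the induced filtration $F$. All of these constructions commute with
biholomorphisms, and with pullback along the projection from a product of $U$ with a
disc.

\begin{rmk}
Properties (V1) and (V2) are part of the statement that $\cO_U$ underlies a Hodge
module \cite[\S 3.2, \S 5.4]{Sa88}. For (V3), see \cite[\S 2]{Sa94} or
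\cite[\S 1.1]{MSS}. When $f\equiv0$ they can be checked directly, with
$V^\alpha\tB_f=\hbar^{\lceil\alpha\rceil}\cO_U[\hbar]\delta$ and $\Phi_f=\cO_U$.
\end{rmk}

\subsection{Hodge modules}\label{subsec:HM}

For a filtered left $\cD$-module $\Psi$ on an $n$-fold, we write
$\DR\Psi=\Omega^\bullet\otimes\Psi[n]$. We filter it so that $F_p\DR\Psi$ has terms
$\Omega^i\otimes F_{p+i}\Psi$.
\begin{enumerate}
\item[(H1)] The module $\Phi_f$ is regular holonomic. There is a natural isomorphism
$\DR\Phi_f\cong\phi_f\otimes\C$, under which the monodromy is $\exp(-2\pi i\nabla)$.
Treat the unipotent and non-unipotent parts separately. On each, after shifting $F$ by
a constant, the graded pieces of the shifted monodromy weight filtration $W$ are pure
Hodge modules. Their primitive parts are polarized by the pairings built from the
self-duality of $\phi_f$ and the logarithm of the monodromy.
\item[(H2)] Let $\Psi$ be a polarizable pure Hodge module of weight $m$, with compact
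support, on a K\"ahler manifold. Then $R\Gamma(\DR\Psi)$ is strict for $F$, and its
$j$th cohomology is a Hodge structure of weight $m+j$.
\end{enumerate}

\begin{rmk}
For (H1), see \cite[\S\S 3.4, 5.1, 5.2, 5.4]{Sa88}. For an open subset of a projective
manifold, (H2) is \cite[Th\'eor\`eme 5.3.1]{Sa88}. This suffices whenever $L$ is
quasi-projective. The general K\"ahler case of (H2) follows from Mochizuki's direct
image theorem \cite{Mo}.
\end{rmk}

\section{The filtration on half-densities}\label{sec:filt}

\subsection{In one chart}

Let $f$ and $U$ be as in \S\ref{subsec:V}, and let $J$ be the Jacobian ideal. Define
$\tV^\beta\cO_U$ to be the image of $F_0\tB_f\cap V^\beta\tB_f$ in
$F_0\tB_f/F_{-1}\tB_f=\cO_U$.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item The $\tV^\beta\cO_U$ are coherent ideals, equal to $\cO_U$ for $\beta\le0$. We
have $J\cdot\tV^\beta\subset\tV^{\beta+1}$. Locally, equality holds for $\beta\gg0$.
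\item For $0\le\alpha<1$ and $p\in\Z$, multiplication by $\hbar^{-p}$ induces an
isomorphism
\[ \gr_{\tV}^{\alpha+p}\cO_U\xrightarrow{\ \sim\ }\gr^F_p\Phi_{f,\alpha}. \]
Under these isomorphisms, multiplication by $-\xi(f)$ corresponds to the action of
$\xi\in T_U$. Multiplication by $f$ corresponds to $\nabla-\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
The operators $\hbar\xi$ and $\hbar\nabla$ preserve $F_0$ and send $V^\beta$ into
$V^{\beta+1}$. They act on $F_0/F_{-1}$ as $-\xi(f)$ and $f$ respectively. This proves
the inclusion in (1). Next,
\[ \gr_{\tV}^\beta\cO_U
 =\frac{F_0\cap V^\beta}{F_0\cap V^{>\beta}+F_{-1}\cap V^\beta}
 =\gr^F_0\gr_V^\beta\tB_f . \]
Multiplication by $\hbar^{-p}$ identifies $F_0V^{\alpha+p}$ with $F_pV^\alpha$, for
all $\alpha$ and $p$. This proves (2).

Since $F_0\subset V^0$, we have $\tV^\beta=\cO_U$ for $\beta\le0$. Now fix
$0<\alpha\le1$, and let $p\ge0$. By (V3),
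\[ \tV^{\alpha+p}\cO_U=G_p:=\gr^F_pV^\alpha B_f\subset\gr^F_pB_f=\cO_U , \]
which is coherent by (V1). The operator $w$ acts on $\gr^FB_f$ as $f$. So (V2) gives
\[ \bigoplus_pG_p/fG_p=\gr^F\big(V^\alpha B_f/V^{\alpha+1}B_f\big). \]
By (V1), the right side is locally finitely generated over $\Sym T_U$. Therefore
$G_{p+1}=JG_p+fG_{p+1}$ for $p\gg0$. Where $f=0$, Nakayama's lemma gives
$G_{p+1}=JG_p$. Elsewhere $J=\cO_U$, so every $\tV^\beta$ is $\cO_U$. Locally there
are only finitely many $\alpha$ to consider, and (1) follows.
\end{proof}

\subsection{Changing the chart}

Write $\cN:=K_M^{1/2}$. Let $\Phi=\bigoplus_\alpha\Phi_\alpha$ be the regular
holonomic $\cD_L$-module with $\DR\Phi=P\otimes\C$, decomposed according to the
eigenvalues of the monodromy.

A framed chart $(\chi,r)$ at $z$ gives three pieces of data near $z$.
\begin{enumerate}
\item[(i)] A filtration $\tV^\beta\cN:=\pi^*(\tV^\beta\cO_U)\cdot\cN$. Since
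$I\cO_M=J$, its associated graded is a module over $\gr_I\cO_X=\Sym T_L$.
\item[(ii)] A filtration $F$ on $\Phi$. It is pulled back along the isomorphism
$\Phi\cong\Phi_f$ that corresponds to $\theta_{\chi,r}$ under the Riemann--Hilbert
correspondence.
\item[(iii)] An isomorphism of graded $\Sym T_L$-modules
\[ c\colon\gr^F\Phi\xrightarrow{\ \sim\ }\gr_{\tV}\cN\otimes K_L^{-1/2}, \]
in which $\gr^F_p\Phi_\alpha$ has degree $\alpha+p$. It is the composite of
$\theta_{\chi,r}$, the inverse of the isomorphism in Lemma \ref{lem:local}(2), and
the frame $r$.
\end{enumerate}

\begin{prop}\label{prop:indep}
The germs at $z$ of \textup{(i)}, \textup{(ii)} and \textup{(iii)} do not depend on the
framed chart.
\end{prop}

\begin{proof}
Replacing $r$ by $-r$ changes nothing: by (P1), two signs cancel in (iii). By Lemma
\ref{lem:connect}, any two charts lie in a connected holomorphic family. So it
suffices to consider a family $(\chi_t,r_t)$ over a small disc $\Delta$ centred at
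$t_0$, and to prove that the data are constant near $t_0$. We may do this separately
for each $\beta$ and each $p$, and we shrink $U$ and $\Delta$ freely.

Let $f(x,t):=f_t(x)$, a function on $U\times\Delta$. Choose coordinates $x_i$ on $U$,
with dual fibre coordinates $p_i$. Lemma \ref{lem:HJ} provides a function
\[ H=\sum_{|\nu|=2,3}h_\nu(x,t)\,p^\nu \]
such that
\begin{equation}\label{eqn:HJ}
\partial_tf+H(x,\partial_xf,t)=0,\qquad \partial_t\pi_t=\eta\circ\pi_t,\qquad
\eta:=\sum_i\frac{\partial H}{\partial p_i}(x,\partial_xf,t)\,\partial_{x_i}.
\end{equation}
It also provides automorphisms $\psi_t$ as in (P2).

\emph{Step 1: restriction to slices.}
The map $(x,t)\mapsto(\psi_t(x),t)$ preserves the slices $t=\text{const}$, and it
transforms $f$ into a function independent of $t$. So we are in a product situation.
Consequently $\tV^\beta\cO_{U\times\Delta}$, $\Phi_f$, $F_p\Phi_f$ and the
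isomorphisms of Lemma \ref{lem:local}(2) restrict on each slice to the corresponding
objects for $f_t$.

\emph{Step 2: a connection in the $t$ direction.}
On $\tB_f$, put $\hat p_i:=-\hbar\partial_{x_i}$, and define
\[ \hat H:=\sum_\nu\tfrac12\big(h_\nu\hat p^\nu+\hat p^\nu h_\nu\big),\qquad
   E:=\partial_t-\hbar^{-1}\hat H . \]
These operators commute with $\hbar$. Since $|\nu|\ge2$, we have
$\hbar^{-1}\hat H\in\hbar\,\cD[\hbar]$. By (V3), this operator sends $V^\alpha$ into
$V^{\alpha+1}$. Hence
\begin{equation}\label{eqn:EV}
E\text{ preserves }V^\alpha\tB_f,\text{ and acts on }\gr_V^\alpha\tB_f\text{ as }
\partial_t .
\end{equation}

We now compute $E$ to leading order in $\hbar$. We have
$\hat p_i(g\delta)=(g\,\partial_if-\hbar\,\partial_ig)\delta$. Evaluate $H$ and its
derivatives at $p=\partial_xf$. Then, modulo $\hbar^2F_0$,
\[ \sum_\nu h_\nu\hat p^\nu(g\delta)\equiv
 \Big(Hg-\hbar\sum_iH_{p_i}\partial_ig
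 -\frac\hbar2\sum_{i,j}H_{p_ip_j}(\partial_i\partial_jf)\,g\Big)\delta . \]
The opposite ordering contributes the additional term
$-\hbar\sum_iH_{p_ix_i}\,g\delta$. The divergence of $\eta$ is
$\sum_iH_{p_ix_i}+\sum_{i,j}H_{p_ip_j}\partial_i\partial_jf$, so averaging gives
\[ \hat H(g\delta)\equiv
   \big(Hg-\hbar(\eta(g)+\tfrac12\dv(\eta)\,g)\big)\delta . \]
On the other hand,
$\partial_t(g\delta)=(\partial_tg-\hbar^{-1}g\,\partial_tf)\delta$. The terms of order
$\hbar^{-1}$ in $E(g\delta)$ cancel by \eqref{eqn:HJ}. Therefore
\begin{equation}\label{eqn:EF}
E\text{ preserves }F_p\tB_f,\text{ and acts on }F_0/F_{-1}\text{ as }
D:=\partial_t+\eta+\tfrac12\dv(\eta).
\end{equation}

Combining \eqref{eqn:EV} and \eqref{eqn:EF}, we obtain three conclusions.
\begin{enumerate}
\item[(a)] $D$ preserves $\tV^\beta\cO_{U\times\Delta}$.
\item[(b)] $\partial_t$ preserves $F_p\Phi_f$.
\item[(c)] The isomorphisms of Lemma \ref{lem:local}(2) intertwine $D$ with
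$\partial_t$.
\end{enumerate}

\emph{Step 3: the filtration on $\cN$.}
Trivialize $K_L^{1/2}$ by a square root $(dx)^{1/2}$ of the coordinate volume form.
The maps $\pi_t$ and the frames $r_t$ identify the pullback of $\cN$ to
$M\times\Delta$ with $\cO_{U\times\Delta}\cdot(dx)^{1/2}$. A fixed point of $M$ moves
in $U$ with velocity $\eta$, by \eqref{eqn:HJ}. The Lie derivative on half-densities
is $\eta+\frac12\dv(\eta)$. So the derivative in $t$ on $M\times\Delta$ corresponds to
$D$.

By (a), the ideal $\tV^\beta\cO_{U\times\Delta}$ thus defines a coherent subsheaf of
the pullback of $\cN$ which is stable under the derivative in $t$. By Lemma
\ref{lem:horiz}, it is pulled back from $M$. By Step 1, (i) is independent of $t$.

\emph{Step 4: the filtration on $\Phi$.}
Let $\pr\colon U\times\Delta\to U$ be the projection. The map
$(x,t)\mapsto(\psi_t(x),t)$ is the identity on $Z\times\Delta$. So it gives an
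isomorphism $\pr^{-1}\phi_{f_{t_0}}[1]\cong\phi_f$. Compose it with
$\theta_{\chi_{t_0},r_{t_0}}$ and apply the Riemann--Hilbert correspondence. The
result is an isomorphism of $\cD_{U\times\Delta}$-modules
\[ \Theta\colon\pr^*\Phi\xrightarrow{\ \sim\ }\Phi_f . \]
By (P2), its restriction to the slice at $t$ corresponds to $\theta_{\chi_t,r_t}$.

By (b), the coherent subsheaf $\Theta^{-1}F_p\Phi_f$ is stable under $\partial_t$.
Locally it lies in the pullback of a coherent $\cO_U$-submodule of $\Phi$. By Lemma
\ref{lem:horiz}, it is pulled back from $U$. So (ii) is independent of $t$.

\emph{Step 5: the isomorphism.}
By Steps 1, 3 and 4, the maps $c_t$ are the restrictions to the slices of a single map
\[ \pr^*\gr^F_p\Phi_\alpha\longrightarrow
   \pr^*\big(\gr_{\tV}^{\alpha+p}\cN\otimes K_L^{-1/2}\big). \]
It is $\cO_{U\times\Delta}$-linear, because the graded pieces are killed by $J$ and
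each $\pi_t$ is the identity on $Z$. It commutes with $\partial_t$: this follows from
the $\cD$-linearity of $\Theta$, from (c), and from the interpretation of $D$ in
Step 3. By Lemma \ref{lem:horiz}, $c_t$ is independent of $t$.
\end{proof}

\subsection{The global filtration}\label{subsec:global}

Proposition \ref{prop:indep} applies at every point of $Z$, so the local data glue.
Away from $Z$ we put $\tV^\beta\cN=\cN$. This agrees with the definition in any chart,
by Lemma \ref{lem:local}(1).

Since $Z$ is compact, we obtain the following. There is a good filtration $F$ on each
$\Phi_\alpha$. There is a filtration $\tV$ of $\cN$ by coherent subsheaves, with jumps
in $\frac1d\Z$ for some $d$, such that
\begin{equation}\label{eqn:good}
\tV^\beta\cN=\cN\ \ (\beta\le0),\qquad
I\cdot\tV^\beta\cN\subset\tV^{\beta+1}\cN,\ \text{ with equality for }\beta\gg0 .
\end{equation}
Finally, there is a canonical isomorphism of graded $\Sym T_L$-modules
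\begin{equation}\label{eqn:c}
\gr^F\Phi\;\cong\;\gr_{\tV}\cN\otimes K_L^{-1/2}.
\end{equation}

On $\Phi_\alpha$, the operator $\nabla-\alpha$ is $-1/2\pi i$ times the logarithm of
the unipotent part of the monodromy, so it is globally defined. By Lemma
\ref{lem:local}(2), it corresponds under \eqref{eqn:c} to multiplication by the
potential of any chart. In particular that multiplication is a well-defined
endomorphism $\kappa$ of $\gr_{\tV}\cN$, of degree one.

\section{Degeneration}

\subsection{Hodge theory of the perverse sheaf}

\begin{prop}\label{prop:strict}
For all $j$, $p$ and $\alpha$, we have
\[ H^j\big(L,\gr^F_p\DR\Phi_\alpha\big)=\gr^F_pH^j_\alpha . \]
Moreover, the powers of the logarithm of the unipotent part of the monodromy are
strict for $F$ on $H^j(Z,P)\otimes\C$.
\end{prop}

\begin{proof}
By (P1), (P2) and the appendix, the transition isomorphism between two framed charts
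at a point is, up to sign, a composite of maps $\psi_*$. Here each $\psi$ is a
biholomorphism intertwining two potentials. Such maps preserve the monodromy, the
weight filtration and the pairings in (H1). A sign does not affect a bilinear pairing.
So these structures are defined globally on $P$. The filtration $F$ is global by
Proposition \ref{prop:indep}.

Given a pairing, being a polarized pure Hodge module is a local condition. Hence,
after the shifts in (H1), each $\gr^W_m\Phi$ is a polarizable pure Hodge module of
weight $m$, supported on $Z$. By (H2), the complex $R\Gamma(L,\DR\Phi)$, with $F$, $W$
and the rational structure $R\Gamma(Z,P)$, is a mixed Hodge complex. Its Hodge
spectral sequence degenerates at $E_1$, by \cite[Scholie 8.1.9]{Deligne}. This is the
first claim. The logarithm of the monodromy is a morphism of mixed Hodge structures of
type $(-1,-1)$, which gives the second.
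\end{proof}

\subsection{Filtering the Ext complex}

\begin{prop}\label{prop:filt}
The complex $\RHom_{\cO_X}(K_L^{1/2},\cN)$ has a canonical finite decreasing
filtration in the derived category of sheaves on $X$. Its graded piece of index
$\alpha+p$ is $\gr^F_p\DR\Phi_\alpha[-n]$.
\end{prop}

\begin{proof}
We deform to the normal cone of $L$. Let $\sigma$ be a variable of degree $-1$, and
put $I^j=\cO_X$ for $j\le0$. Define a sheaf of graded rings and a graded module by
\[ \cR:=\bigoplus_{m\in\Z}I^{\lceil m/d\rceil}\sigma^{-m},\qquad
   \cN_\cR:=\bigoplus_{m\in\Z}\tV^{m/d}\cN\cdot\sigma^{-m}. \]
The stalks of $\cR$ are Noetherian. By \eqref{eqn:good}, the stalks of $\cN_\cR$ are
finitely generated over them. We have
\[ \cR/\sigma=\Sym T_L,\qquad \cN_\cR/\sigma=\gr_{\tV}\cN,\qquad
   \cR[\sigma^{-1}]=\cO_X[\sigma^{\pm1}]. \]

If $p_1,\dots,p_n$ are local equations for $L$, then the elements
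$y_i:=p_i\sigma^{-d}$ form a regular sequence in $\cR$, with quotient
$\cO_L[\sigma]$. So $K_L^{1/2}[\sigma]$ is a graded $\cR$-module with local Koszul
resolutions. Let $C^m$ be the degree $m$ part of
\[ C:=\RHom_\cR\big(K_L^{1/2}[\sigma],\cN_\cR\big). \]
Locally, $C^m$ is the Koszul complex of $p_1,\dots,p_n$, with $i$th term
$\bigwedge^i\C^n\otimes\tV^{m/d+i}\cN$. Multiplication by $\sigma$ gives maps
$C^{m+1}\to C^m$. We identify the two ends and the graded pieces of this tower.

Inverting $\sigma$ gives compatible maps $C^m\to\RHom_{\cO_X}(K_L^{1/2},\cN)$. By the
local description, these are isomorphisms for $m\le-nd$.

The sheaves $\cR$, $K_L^{1/2}[\sigma]$ and $\cN_\cR$ have no $\sigma$-torsion. So the
cone of $\sigma$ on $C$ is
\[ \RHom_{\Sym T_L}\big(K_L^{1/2},\gr_{\tV}\cN\big)
   \cong\RHom_{\Sym T_L}\big(\cO_L,\gr^F\Phi\big), \]
where we have used \eqref{eqn:c}. The global Koszul resolution of $\cO_L$ identifies
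this with $\Omega_L^\bullet\otimes\gr^F\Phi=\gr^F\DR\Phi[-n]$. Thus the cone of
$C^{m+1}\to C^m$ is $\gr^F_p\DR\Phi_\alpha[-n]$, where $m/d=\alpha+p$.

Since $F$ is good and $Z$ is compact, these cones are acyclic for all $m\ge m_0$, for
some $m_0$. Each stalk of the cohomology of $C$ is a finitely generated graded module
over $\cO_{L,z}[\sigma]$, so it vanishes in large degrees. It follows that $C^m$ is
acyclic for all $m\ge m_0$.

The complexes $C^m$, placed in index $m/d$, form the required filtration. Replacing
$d$ by a multiple does not change it.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{subsec:pf}

\begin{thm}[Theorem \ref{thm:A}]
For every $k$, we have $\dim\Ext^k=\dim H^{k-n}(Z,P)$, and $H^k(X,\cK)$ is free over
$\C[[\hbar]]$.
\end{thm}

\begin{proof}
Propositions \ref{prop:filt} and \ref{prop:strict} give a convergent spectral sequence
with finitely many non-zero terms, whose first page in total degree $k$ is
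\begin{equation}\label{eqn:ss2}
\bigoplus_{\alpha,p}\gr^F_pH^{k-n}_\alpha\Longrightarrow\Ext^k .
\end{equation}
Therefore
\[ \dim\Ext^k\le\dim H^{k-n}(Z,P). \]

By (Q1), $H^k(X,\cK)$ is a finitely generated $\C[[\hbar]]$-module. Since $\cK$ is
supported on the compact set $Z$, taking cohomology commutes with inverting $\hbar$.
So its rank is $\dim H^{k-n}(Z,P)$, by (Q2). Let $\tau_k$ be the number of cyclic
summands in its torsion submodule. By (Q1) and the universal coefficient sequence,
\[ \dim\Ext^k=\dim H^{k-n}(Z,P)+\tau_k+\tau_{k+1}. \]
Comparing the two displays, we find that every $\tau_k$ vanishes and that the
dimensions agree. The absence of torsion is the degeneration of \eqref{eqn:ss}.
\end{proof}

\begin{thm}[Theorem \ref{thm:B}]
Let $V$ be the filtration on $\Ext^k$ induced by Proposition \ref{prop:filt}. Then
$\gr_V^{\alpha+p}\Ext^k\cong\gr^F_pH^{k-n}_\alpha$, and $\rk\kappa^m=\rk N^m$ for all
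$m\ge0$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:A}, the two sides of \eqref{eqn:ss2} have the same dimension. So
that spectral sequence degenerates, which gives the isomorphisms.

The endomorphism $\kappa$ of \S\ref{subsec:global} is $\Sym T_L$-linear. It therefore
acts on the first page of \eqref{eqn:ss2}, which we have just identified with
$\gr_V\Ext^k$. There it corresponds to $-\frac1{2\pi i}\gr^FN$. By Proposition
\ref{prop:strict}, $N^m$ is strict for $F$, so it has the same rank as its associated
graded.
\end{proof}

\appendix

\section{Families of charts}

We prove the three elementary lemmas used in Proposition \ref{prop:indep}. The first
joins any two charts by a family. The second describes how the potential varies in a
family. The third converts a connection in the parameter into independence of the
parameter.

\subsection{Connectedness}

\begin{lem}\label{lem:connect}
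Any two charts at $z$ belong to a holomorphic family of charts, parametrized by a
connected open subset of $\C$.
\end{lem}

\begin{proof}
Write $\chi_1\circ\chi_0^{-1}$ as $(x,p)\mapsto(x',p')$. This map is symplectic and
fixes the zero section pointwise. So $\partial p'/\partial p$ is the identity along
the zero section, and $(x,p')$ are local coordinates. The closed form
$p\,dx+x'\,dp'$ has a primitive of the form $x\cdot p'+h(x,p')$, where
$h\in(p')^2$.

For $t\in\C$, the equations
\[ p=p'+t\,\partial_xh,\qquad x'=x+t\,\partial_{p'}h \]
define a germ of a symplectomorphism fixing the zero section pointwise. Let $\chi_t$
be its composite with $\chi_0$. Let $b$ be the Hessian of $h$ in $p'$ at $z$, and let
$A$ be the Hessian of $f_0$ at $z$. Then $\chi_t(M)$ is a graph near $z$ exactly when
$\det(1+t\,bA)\ne0$. This polynomial in $t$ is non-zero at $0$ and at $1$, and the
complement of its roots is connected.
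\end{proof}

\subsection{The Hamilton--Jacobi equation}

\begin{lem}\label{lem:HJ}
Let $\chi_t$ be a holomorphic family of charts at $z$, for $t$ near $t_0$. There is a
function $H=\sum_{|\nu|=2,3}h_\nu(x,t)p^\nu$ satisfying \eqref{eqn:HJ}. There are also
automorphisms $\psi_t$ as in \textup{(P2)}.
\end{lem}

\begin{proof}
The vector field $(\partial_t\chi_t)\circ\chi_t^{-1}$ is symplectic and vanishes along
the zero section. So it has the form $\dot x=\partial_pH'$, $\dot p=-\partial_xH'$,
with
\[ H'=\sum_{i,j}a^{ij}(x,p,t)\,p_ip_j . \]
Differentiate the relation $p=\partial_xf(x,t)$ along the trajectory of a point of
$M$. We find that $\partial_tf+H'(x,\partial_xf,t)$ is independent of $x$. It vanishes
at $x=z$, so it vanishes identically. The equation for $\dot x$ is the formula for
$\partial_t\pi_t$. Thus \eqref{eqn:HJ} holds for $H'$.

Those equations involve only the values of $H'$ and $\partial_pH'$ at
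$p=\partial_xf$. So they still hold when each $a^{ij}$ is replaced by its first-order
Taylor polynomial in $p$, centred at $p=\partial_xf(x,t)$. The resulting function $H$
is a polynomial in $p$, with terms of degrees $2$ and $3$ only.

Finally, put
\[ \zeta:=\sum_{i,j}a^{ij}(x,\partial_xf,t)\,(\partial_jf)\,\partial_{x_i}. \]
Then $(\partial_t+\zeta)f=0$, and the coefficients of $\zeta$ lie in the ideal of
$Z\times\Delta$. The flow $\psi_t$ of $\zeta$, started at time $t_0$, is therefore the
identity on $Z$ and satisfies $f_t\circ\psi_t=f_{t_0}$.
\end{proof}

\subsection{Horizontal subsheaves}

\begin{lem}\label{lem:horiz}
Let $\cG$ and $\cG'$ be coherent sheaves on a complex manifold $U$, and let
$\pr\colon U\times\Delta\to U$ be the projection. A coherent subsheaf of $\pr^*\cG$
which is stable under $\partial_t$ is locally pulled back from $U$. So is an
$\cO$-linear map $\pr^*\cG\to\pr^*\cG'$ which commutes with $\partial_t$.
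\end{lem}

\begin{proof}
We first show that a section of $\pr^*\cG$ killed by $\partial_t$ is locally pulled
back. Present $\cG$ as the cokernel of a matrix $R(x)$, and lift the section to a
vector $g(x,t)$. Then $\partial_tg=R(x)v(x,t)$ for some $v$. Integrating in $t$ shows
that $g(x,t)$ and $g(x,t_0)$ define the same section. Applied to the images of
generators of $\cG$, this proves the statement about maps.

Now let $s$ be a column of local generators of a stable subsheaf. Then
$\partial_ts=As$ for some holomorphic matrix $A$. Solve $\partial_tY=-YA$, with $Y=1$
at $t=t_0$. The entries of $Ys$ generate the same subsheaf and are killed by
$\partial_t$.
\end{proof}

\end{document}
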